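\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}

\newtheorem{mthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Setup}[theorem]{Setup}

\DeclareMathOperator{\lev}{lev}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\s}{\subseteq}

\title[Linear and small extremally disconnected groups]{A model without linear or small extremally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
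We prove that ZFC does not decide whether there is a nondiscrete extremally disconnected group with a linear topology, nor whether there is one of cardinality less than $\beth_\omega$. This settles Arhangel'skii's problem \cite{Arh} for these two classes, extending the solution for countable groups by Reznichenko and Sipacheva \cite{RS}. The proof rests on a fractional version of the $Q$-measures of Avil\'es, Mart\'inez-Cervantes, Poveda and S\'aenz \cite{AMPS}.
\end{abstract}

\maketitle

\section{Introduction}

A topological space is \emph{extremally disconnected} if disjoint open sets have disjoint closures. In 1967 A.~V.~Arhangel'skii \cite{Arh} asked whether a nondiscrete Hausdorff topological group can have this property. S.~Sirota \cite{Sirota} found an example under the Continuum Hypothesis, and A.~Louveau \cite{Louveau} showed that a selective ultrafilter is enough. Their groups are countable and \emph{linear}, meaning that the open subgroups form a base at the identity. Under additional axioms, V.~I.~Malykhin \cite{Mal75,Mal79} constructed further examples, including one in which every countable subset is closed and discrete. Whether an example exists in ZFC became one of the best known problems on topological groups; see \cite[\S4.5]{AT}.

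The main negative result is due to E.~Reznichenko and O.~Sipacheva \cite{RS}: if there are no rapid ultrafilters, then every \emph{countable} extremally disconnected group is discrete. By a theorem of A.~Miller \cite{Miller}, this happens in Laver's model. Their result does not apply to groups whose countable subgroups are all discrete. As far as we know, the problem has remained open for such groups, even for linear ones of cardinality $\aleph_1$. We prove the following.

\begin{mthm}[Independence of extremally disconnected groups]\label{main}
If $\mathrm{ZFC}$ is consistent, then it is consistent that every extremally disconnected group which is linear, or has cardinality less than $\beth_\omega$, is discrete. Hence the existence of a nondiscrete extremally disconnected group in either class is independent of $\mathrm{ZFC}$.
\end{mthm}

There is no bound on the cardinality in the linear case. The model also has no ccc or Lindel\"of examples of any cardinality, and its continuum can be arbitrarily large. We do not settle the unrestricted problem over ZFC, because the proof leaves out certain nonlinear groups of cardinality at least $\beth_\omega$. It does follow that the unrestricted problem is independent of Zermelo set theory with Choice (Corollary~\ref{cor:zc}).

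Our starting point is an idea of A.~Avil\'es, G.~Mart\'inez-Cervantes, A.~Poveda and L.~S\'aenz \cite{AMPS}. For a problem on biduals of Banach spaces, they passed from $Q$-points to \emph{$Q^+(\omega)$-measures}: finitely additive measures on $\omega$, vanishing on points, for which each partition into finite sets has a selector of positive measure. They proved that Laver's model has none. Measures matter here for another reason. Seen from the ground model, an ultrafilter in a random extension is a measure, and a selector in that extension is a system of weights. So we relax the notion of selector as well.

\begin{definition}
Let $l=(l_k)_{k\in\omega}$ be a strictly increasing sequence of natural numbers. A \emph{weight for $l$} is a function $w\colon\omega\to[0,\infty)$ such that
$$\sum_{l_k\leq n<l_{k+1}}w(n)\leq 2^k\quad\text{for every }k\in\omega.$$
Let $\mu\colon\mathcal P(\omega)\to[0,1]$ be a finitely additive probability vanishing on finite sets. We call $\mu$ a \emph{fractional $Q$-measure} if for every $l$ there are a weight $w$ for $l$ and $\varepsilon>0$ such that $\sum_{n\notin Z}w(n)=\infty$ whenever $\mu(Z)<\varepsilon$.
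\end{definition}

A normalized $Q^+(\omega)$-measure is a fractional $Q$-measure: take for $w$ the indicator of a selector of positive measure. Theorem~\ref{main} is obtained by putting together two results.

\begin{theorem}\label{thm:laver}
There are no fractional $Q$-measures in Laver's model.
\end{theorem}

Recall that a topological group is \emph{$\lambda$-narrow} if, for each neighborhood of the identity, at most $\lambda$ left translates of it cover the group.

\begin{theorem}\label{thm:groups}
Suppose that there are no fractional $Q$-measures and no measurable cardinals. Let $\theta$ be an uncountable cardinal such that $2^\lambda=\lambda^+$ for all $\lambda\geq\theta$. After adding $\theta^+$ random reals, every extremally disconnected group which is linear, or is $\lambda$-narrow for some $\lambda<\beth_\omega$, is discrete.
\end{theorem}

The first part of the paper (\S\ref{sec:measures}) concerns measures. In \S\ref{sec:laver} we prove Theorem~\ref{thm:laver} along the lines of \cite{AMPS}, which in turn builds on \cite{Miller}. We reflect the measure to an intermediate model and force the weight into one of many disjoint sets, one of which must have small measure. In \S\ref{sec:ultrafilters} we deduce that no ultrafilter in a random extension is rapid. For random reals over the Mathias model, this conclusion is due to H.~Judah and S.~Shelah \cite{JS}.

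The second part (\S\ref{sec:groups}) proves Theorem~\ref{thm:groups}. In \S\ref{sec:colorings} we show that homogeneous sets for independent random colorings of a properly labeled complete graph have small intersections. In \S\ref{sec:graphs} we attach a sequence of such graphs to an arbitrary extremally disconnected group, so that neighborhoods of zero yield homogeneous sets. In \S\ref{sec:proof} the failure of rapidity makes the intersections of these sets large, which is a contradiction. The idea of applying non-rapidity to sums of pairs from a neighborhood comes from \cite{RS}. Section~\ref{sec:questions} lists open questions.

\section{Preliminaries}\label{sec:prelim}

A \emph{measure on $\omega$} is a finitely additive probability on $\mathcal P(\omega)$ that vanishes on finite sets. We write $\theta^{+n}$ for the $n$-th cardinal successor of $\theta$.

\smallskip

A \emph{Laver condition} is a tree $T$ of strictly increasing finite sequences of natural numbers with a \emph{stem}: a node comparable with all nodes, such that every node extending it has infinitely many immediate successors. For $s\in T$, let $T_s$ be the tree of nodes comparable with $s$. If a name is forced to lie in a given finite set, then some subcondition with the same stem decides it (\emph{pure decision}).

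\emph{Laver's model} \cite{Laver} is the extension $\bV_{\omega_2}$ of a model $\bV$ of GCH by the countable support iteration $\mathbb P_{\omega_2}$ of Laver forcing. We write $\bV_\alpha$ for the extension by $\mathbb P_\alpha$. The following properties can be found in \cite{Laver} and \cite[Chapters 6 and 7]{BJ}.

\begin{fact}\label{fact:laver}\hfill
\begin{enumerate}
\item $\mathbb P_{\omega_2}$ is proper and $\aleph_2$-cc. In $\bV_{\omega_2}$ we have $2^\lambda=\lambda^+$ for all $\lambda\geq\aleph_1$.
\item If $\alpha<\omega_2$, then $\bV_\alpha$ satisfies $\mathrm{CH}$. If $\alpha$ has cofinality $\omega_1$, then every real of $\bV_\alpha$ belongs to some $\bV_\beta$ with $\beta<\alpha$.
\item (Laver property) Let $(F_k)_{k}\in\bV_\alpha$ be a sequence of finite sets, and let $a\in\prod_kF_k$ belong to $\bV_{\omega_2}$. There is $(S_k)_k\in\bV_\alpha$ with $a(k)\in S_k\s F_k$ and $|S_k|\leq2^k$ for all $k$.
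\end{enumerate}
\end{fact}

Random reals are added by the measure algebra $\mathbb B_I$ of $2^I$, whose probability we denote by $\Pr$. This algebra is ccc, and each of its elements depends on countably many coordinates. For $J\s I$, the extension by $\mathbb B_I$ is an extension by $\mathbb B_J$ followed by an extension by $\mathbb B_{I\setminus J}$. In the intermediate model, an event depending on $S\s I$ becomes an event depending on $S\setminus J$. See \cite{KunenRandom}.

\smallskip

All topological groups are Hausdorff. An extremally disconnected group has a base of clopen sets, and its open subgroups are extremally disconnected. A group is \emph{Boolean} if every element is its own inverse. Such groups are vector spaces over the field with two elements, and we write them additively.

\begin{fact}[Malykhin \cite{Mal75}; see {\cite[\S4.5]{AT}}]\label{fact:boolean}
Every extremally disconnected group has an open Boolean subgroup.
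\end{fact}

The next fact goes back to J.~Isbell \cite{Isbell}.

\begin{fact}\label{fact:isbell}
Suppose that there are no measurable cardinals. In a nondiscrete extremally disconnected group $G$, some countable family of neighborhoods of the identity has an intersection with empty interior.
\end{fact}

\begin{proof}
Let $\mathcal C$ be a maximal disjoint family of nonempty clopen sets omitting the identity. Its union is dense. The subfamilies $\mathcal A\s\mathcal C$ for which $\overline{\bigcup\mathcal A}$ contains the identity form a nonprincipal ultrafilter on $\mathcal C$. This ultrafilter is not countably complete, so $\mathcal C=\bigcup_n\mathcal A_n$ with no $\mathcal A_n$ in it. The neighborhoods $G\setminus\overline{\bigcup\mathcal A_n}$ are as required.
\end{proof}

\section{On fractional $Q$-measures}\label{sec:measures}

\subsection{A model without fractional $Q$-measures}\label{sec:laver}

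We need the following form of the ``catching-our-tail'' lemma of \cite{AMPS}.

\begin{lemma}\label{lem:reflect}
If $\mu$ is a measure on $\omega$ in $\bV_{\omega_2}$, then for some $\alpha<\omega_2$ the restriction of $\mu$ to $\mathcal P(\omega)\cap\bV_\alpha$ belongs to $\bV_\alpha$.
\end{lemma}

\begin{proof}
Work in $\bV$ with a name $\dot\mu$. For $\beta<\omega_2$, fix $\aleph_1$ many $\mathbb P_\beta$-names that are forced to list $\mathcal P(\omega)\cap\bV_\beta$. For each such name $\dot A$ and each rational $q$, choose a maximal antichain of $\mathbb P_{\omega_2}$ deciding whether $\dot\mu(\dot A)<q$. By the $\aleph_2$-cc, the supports of all conditions in these antichains are contained in some $\psi(\beta)<\omega_2$.

Let $\alpha<\omega_2$ have cofinality $\omega_1$ and be closed under $\psi$. The generic filter on $\mathbb P_\alpha$ meets all the antichains chosen for $\beta<\alpha$. By Fact~\ref{fact:laver}(2), the required restriction can be computed from this filter.
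\end{proof}

Miller's argument places a sparse set inside one of several almost disjoint ground model sets. For weights we also need to control the gaps of the sparse set. Below, $(\dot l_k)_k$ is the name of the Laver real.

\begin{lemma}\label{lem:split}
Let $T$ be a Laver condition forcing that $\dot Q_k\s[\dot l_k,\dot l_{k+1})$ and $|\dot Q_k|\leq8^k$ for all $k$, and let $m\geq1$. There are pairwise disjoint sets $Z_i\s\omega$ and conditions $T_i\leq T$, for $i<m$, such that $T_i$ forces the following:
\begin{itemize}
\item[$(\star)_{Z_i}$] for all but finitely many $k$, the set $[\dot l_k,\dot l_{k+1})\setminus Z_i$ is contained in a subinterval of $[\dot l_k,\dot l_{k+1})$ disjoint from $\dot Q_k$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that the stem is nonempty. In what follows, $s$ ranges over the nodes extending the stem. Shrinking $T$ level by level, we arrange that whenever $s$ has length $k+1$:
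\begin{enumerate}
\item each $T_{s^\frown n}$ forces $\dot Q_k$ to equal a set $Q(s,n)\s[\max s,n)$;
\item the sets $Q(s,n)$, for $s^\frown n\in T$, form a $\Delta$-system with root $R(s)$.
\end{enumerate}
Clause (1) uses pure decision. Clause (2) uses the fact that a sequence of sets of bounded finite size has a subsequence forming a $\Delta$-system. Each level is changed only finitely often, so the result is a condition.

Fix $a\in\omega$. Only finitely many nodes $s$ satisfy $\max s\leq a$, and for each of them at most one $n$ satisfies $a\in Q(s,n)\setminus R(s)$. So there is a strictly increasing $h\in\omega^\omega$, with $h(a)>a$, such that
$$R(s)\s[0,h(\max s)]\qquad\text{and}\qquad a\in Q(s,n)\setminus R(s)\ \Longrightarrow\ n\leq h(a).$$
Put $a_0=0$ and $a_{j+1}=h(a_j)$, and let $j(n)$ be the index $j$ with $a_j\leq n<a_{j+1}$. Then $j(h(n))\leq j(n)+1$. Therefore $T$ forces that, for all large $k$, each $q\in\dot Q_k$ satisfies
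\begin{equation}\label{eq:ends}
j(q)\leq j(\dot l_k)+1\qquad\text{or}\qquad j(q)\geq j(\dot l_{k+1})-1.
\end{equation}

Run through a list in which each pair $(s,i)$ with $i<m$ occurs infinitely often. At $(s,i)$, choose $n$ such that $s^\frown n\in T$ and $j(n)\geq j(n')+3$ for all previously chosen $n'$, and put $n$ into a set $B_i$. Let $T_i$ consist of the nodes of $T$ whose entries after the stem lie in $B_i$. This is a condition. The sets
$$Z_i=\{n\in\omega:|j(n)-j(b)|\leq1\text{ for some }b\in B_i\}$$
are pairwise disjoint. If $l_k,l_{k+1}\in B_i$, then $[l_k,l_{k+1})\setminus Z_i$ is contained in
$$\{n:j(l_k)+2\leq j(n)\leq j(l_{k+1})-2\}.$$
This is a possibly empty subinterval of $[l_k,l_{k+1})$, and by \eqref{eq:ends} it misses $Q_k$ when $k$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:laver}]
Let $\mu$ be a measure on $\omega$ in $\bV_{\omega_2}$. Take $\alpha$ from Lemma~\ref{lem:reflect}, and let $l\in\bV_{\alpha+1}$ be the Laver real added over $\bV_\alpha$. Given a weight $w\in\bV_{\omega_2}$ for $l$ and $\varepsilon>0$, we must find $Z$ with $\mu(Z)<\varepsilon$ and $\sum_{n\notin Z}w(n)<\infty$. Write $w(E)=\sum_{n\in E}w(n)$.

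Let $Q'_k$ be the set of those $n\in[l_k,l_{k+1})$ for which the real interval
$$\big(\,w([l_k,n)),\ w([l_k,n])\,\big]$$
contains an integer multiple of $2^{-k}$. Then $|Q'_k|\leq4^k$, and every subinterval of $[l_k,l_{k+1})$ disjoint from $Q'_k$ has weight less than $2^{-k}$. Apply the Laver property over $\bV_{\alpha+1}$, with $F_k$ the family of subsets of $[l_k,l_{k+1})$ of size at most $4^k$. Taking unions, we get $(Q_k)_k\in\bV_{\alpha+1}$ with $Q'_k\s Q_k\s[l_k,l_{k+1})$ and $|Q_k|\leq8^k$.

In $\bV_\alpha$, choose a name $(\dot Q_k)_k$ for this sequence such that every condition forces $\dot Q_k\s[\dot l_k,\dot l_{k+1})$ and $|\dot Q_k|\leq8^k$. Consider the set of Laver conditions that force $(\star)_Z$ for some $Z\in\bV_\alpha$ with $\mu(Z)<\varepsilon$. It belongs to $\bV_\alpha$ by the choice of $\alpha$. It is dense by Lemma~\ref{lem:split}, since one of $m>1/\varepsilon$ disjoint sets has measure less than $\varepsilon$. By genericity, $(\star)_Z$ holds for some $Z$ with $\mu(Z)<\varepsilon$. Then $w([l_k,l_{k+1})\setminus Z)<2^{-k}$ for all large $k$, as required.
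\end{proof}

\subsection{Ultrafilters in random extensions}\label{sec:ultrafilters}

The next statement is the form of non-rapidity that we use.

\begin{prop}\label{prop:nonrapid}
Suppose that there are no fractional $Q$-measures. In any extension by a measure algebra, for each free ultrafilter $\mathcal U$ on $\omega$ there is a strictly increasing sequence $(l_k)_k$ such that every $B\in\mathcal U$ satisfies
$$|B\cap[l_k,l_{k+1})|>2^k\quad\text{for infinitely many }k.$$
\end{prop}

\begin{proof}
Suppose that a condition $b$ forces $\dot{\mathcal U}$ to be a counterexample. In the ground model, $\mu(A)=\Pr(A\in\dot{\mathcal U}\mid b)$ defines a measure on $\omega$. Let $l$ witness that $\mu$ is not a fractional $Q$-measure.

There is a name $\dot B$ such that $b$ forces $\dot B\in\dot{\mathcal U}$ and $|\dot B\cap[l_k,l_{k+1})|\leq2^k$ for all $k$, since finitely many exceptions can be deleted. Thus $w(n)=\Pr(n\in\dot B\mid b)$ is a weight for $l$. Choose $Z$ with $\mu(Z)<1/2$ and $\sum_{n\notin Z}w(n)<\infty$. By the Borel--Cantelli lemma, $b$ forces that $\dot B\setminus Z$ is finite. Hence $b$ forces $Z\in\dot{\mathcal U}$, and $\mu(Z)=1$. This is a contradiction.
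\end{proof}

\section{A model without linear or small extremally disconnected groups}\label{sec:groups}

\begin{Setup}
Let $\bW$ and $\theta$ satisfy the hypotheses of Theorem~\ref{thm:groups}, and put $\kappa=\theta^+$. Let $r\colon\kappa\times\theta\to2$ be $\mathbb B_{\kappa\times\theta}$-generic over $\bW$. We write $\bM=\bW[r]$ and $\bM_\gamma=\bW[r{\upharpoonright}(\gamma\times\theta)]$.
\end{Setup}

The algebra $\mathbb B_{\kappa\times\theta}$ is ccc and has size $\kappa=2^\theta$. Hence $\bM$ satisfies $2^{\aleph_0}=\theta^+$ and $2^\lambda=\lambda^+$ for all $\lambda\geq\theta$. In particular, $\beth_\omega=\sup_n\theta^{+n}$ in $\bM$. By the L\'evy--Solovay theorem \cite[Chapter 21]{Jech}, $\bM$ has no measurable cardinals.

\subsection{Colorings of Latin graphs}\label{sec:colorings}

\begin{definition}
A \emph{Latin graph} is a set $P$ with a function $e$ assigning a \emph{label} $e(x,y)=e(y,x)$ to each pair of distinct points, so that $e(x,y)\neq e(x,z)$ whenever $x,y,z$ are distinct. A \emph{coloring} is a function $c$ from the labels to $\{0,1\}$. A set $X\s P$ is \emph{$c$-homogeneous} if $c\circ e$ is constant on its pairs, and \emph{rainbow} if $e$ is injective on its pairs.
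\end{definition}

The first lemma adapts a diagonalization of Erd\H{o}s, Hajnal and Rado \cite{EHR}.

\begin{lemma}\label{lem:stepdown}
If $\lambda$ is infinite and $2^\lambda=\lambda^+$, then every Latin graph $(P,e)$ of size $\lambda^+$ has a coloring with no homogeneous set of size $\lambda^+$.
\end{lemma}

\begin{proof}
Given $y,u,v$, at most one $x$ satisfies $e(x,y)=e(u,v)$. Write $P$ as the union of a continuous increasing chain $(P_\xi)_{\xi<\lambda^+}$ of sets of size $\lambda$, each closed under this partial operation. Let $L_\xi$ be the set of labels of pairs from $P_\xi$. List the subsets of $P$ of size $\lambda$ as $(A_\eta)_{\eta<\lambda^+}$.

If $x\in P_{\xi+1}\setminus P_\xi$, $\eta<\xi$ and $A_\eta\s P_\xi$, then $\{e(x,y):y\in A_\eta\}$ is a subset of $L_{\xi+1}\setminus L_\xi$ of size $\lambda$. For fixed $\xi$ there are at most $\lambda$ such sets. By a recursion of length $\lambda$, color $L_{\xi+1}\setminus L_\xi$ so that each of them receives both colors. Color $L_0$ arbitrarily.

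Let $X\s P$ have size $\lambda^+$, and choose $\eta$ with $A_\eta\s X$. There is $\xi>\eta$ such that $A_\eta\s P_\xi$ and $X$ meets $P_{\xi+1}\setminus P_\xi$. So $X$ is not homogeneous.
\end{proof}

The finite estimates in the next proof are standard. See Babai \cite{Babai} for rainbow subsets, and Alon and Orlitsky \cite{AO} for cliques in random Cayley graphs.

\begin{lemma}\label{lem:squares}
There is an absolute constant $C$ with the following property. Let $(P,e)$ be a Latin graph. In a measure algebra, let $\dot c$ be a name for a coloring whose values are independent fair bits, and let $\dot X$ be forced to be $\dot c$-homogeneous. Then
$$\sum_{x\in P}\Pr(x\in\dot X)^2\leq C.$$
\end{lemma}

\begin{proof}
First, every set of at least $t^3$ points contains a rainbow set of size $t$. Indeed, suppose that $R$ is a maximal rainbow subset and $|R|<t$. Every other point $x$ of the set satisfies $e(x,y)=e(u,v)$ for some $y,u,v\in R$. So the set has at most $|R|+|R|\binom{|R|}{2}<t^3$ points.

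Let $n\geq1$, let $F\s P$ have at most $2^n$ points, and put $t=4n+1$. A rainbow set of size $t$ is homogeneous with probability $2^{1-\binom t2}=2^{1-2nt}$. Therefore
$$\Pr(|\dot X\cap F|\geq t^3)\leq2^{nt}\,2^{1-2nt}\leq2^{-n}.$$
Taking the expectation of $|\dot X\cap F|$ gives
$$\sum_{x\in F}\Pr(x\in\dot X)\leq b_n:=(4n+1)^3+1.$$

Now let $p_1\geq p_2\geq\dots$ be the values of $\Pr(x\in\dot X)$ at finitely many distinct points. If $2^{n-1}\leq i<2^n$, then $ip_i\leq b_n$, and so $p_i\leq2^{1-n}b_n$. It follows that
$$\sum_ip_i^2\leq C:=\sum_{n\geq1}2^{1-n}b_n^2<\infty.$$
Taking the supremum over finite sets of points completes the proof.
\end{proof}

We now compare two independent colorings. This is in the spirit of Kunen's theorem \cite{KunenPoints} that the random model has no selective ultrafilters.

\begin{prop}\label{prop:two}
In $\bM$, let $(P_k,e_k)_{k\in\omega}$ be Latin graphs of size at most $\theta$, and let $L$ be the set of all their labels. Suppose that a $c$-homogeneous set $Y_k(c)\s P_k$ is given for every $c\colon L\to2$ and every $k$. Then there are $c,c'$ such that
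$$|Y_k(c)\cap Y_k(c')|\leq2^k\quad\text{for all but finitely many }k.$$
\end{prop}

\begin{proof}
We may assume that $L$ and all the $P_k$ are subsets of $\theta$. By the ccc, the sequence of graphs belongs to $\bM_\delta$ for some $\delta<\kappa$. For $\delta\leq\alpha<\kappa$, define $c_\alpha\colon L\to2$ by $c_\alpha(\xi)=r(\alpha,\xi)$.

In $\bM_\delta$, choose a family of names $\dot Y^\alpha_k$ for the sets $Y_k(c_\alpha)$, such that every condition forces $\dot Y_k^\alpha$ to be a $\dot c_\alpha$-homogeneous subset of $P_k$. Fix $\alpha$. By Lemma~\ref{lem:squares}, only countably many of the events ``$x\in\dot Y^\alpha_k$'' have positive probability. So there is a countable set $S_\alpha\s\kappa$ such that all these events depend only on $S_\alpha\times\theta$.

Apply Fodor's lemma to $\alpha\mapsto\sup(S_\alpha\cap\alpha)$ on the ordinals of cofinality $\omega_1$. We get $\gamma\in[\delta,\kappa)$ such that $S_\alpha\cap\alpha\s\gamma$ for unboundedly many $\alpha$. Choose two such ordinals $\alpha,\beta$ with $\gamma\leq\alpha<\beta$ and $S_\alpha\s\beta$. Then $S_\alpha\cap S_\beta\s\gamma$.

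Now work in $\bM_\gamma$. Each of $\dot c_\alpha$ and $\dot c_\beta$ still consists of independent fair bits. The events ``$x\in\dot Y^\alpha_k$'' and ``$x\in\dot Y^\beta_k$'' depend on disjoint sets of coordinates. By Lemma~\ref{lem:squares} and the Cauchy--Schwarz inequality, the expected size of $\dot Y^\alpha_k\cap\dot Y^\beta_k$ is
$$\sum_{x\in P_k}\Pr(x\in\dot Y^\alpha_k)\Pr(x\in\dot Y^\beta_k)\leq C.$$
Thus $\Pr(|\dot Y^\alpha_k\cap\dot Y^\beta_k|>2^k)\leq C2^{-k}$. By the Borel--Cantelli lemma, $c_\alpha$ and $c_\beta$ are as required.
\end{proof}

\subsection{A Latin graph for each interval}\label{sec:graphs}

This subsection takes place in ZFC.

\begin{Setup}\label{setup:group}
Let $G$ be an extremally disconnected Boolean group. Let $G=U_0\supseteq U_1\supseteq\cdots$ be clopen neighborhoods of $0$ such that $U_{n+1}+U_{n+1}\s U_n$ and $\bigcap_nU_n$ has empty interior. The \emph{level} of $x\in G$ is
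$$\lev(x)=\sup\{n:x\in U_n\}\in\omega\cup\{\infty\}.$$
For a neighborhood $V$ of $0$, let $B(V)$ be the set of finite levels of points of $V$. Let $\mathcal U$ be the filter generated by the sets $B(V)$.
\end{Setup}

Each $B(V)$ is nonempty, and $B(U_n)\s[n,\infty)$. For $A\s\omega$, the sets $\lev^{-1}[A]$ and $\lev^{-1}[\omega\setminus A]$ are disjoint and open, so some neighborhood of $0$ misses one of them. Hence $\mathcal U$ is a free ultrafilter.

If the $U_n$ were subgroups, we could take their quotients as our graphs. In general, extremal disconnectedness lets us form these quotients locally. Let $A\in\mathcal U$ be the set of even numbers or the set of odd numbers. Fix an open neighborhood $D$ of $0$ such that $B(D+D+D+D)\s A$. Then
\begin{equation}\label{eq:ultra}
n\in A,\quad x,y\in U_n,\quad x+y\in D+D+D+D\quad\Longrightarrow\quad x+y\in U_n.
\end{equation}
Indeed, the level of $x+y$ is at least $n-1$, and it cannot equal $n-1$.

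For $n\in A$ and $z\in D+D$, define the open set
$$[z]_n=(z+U_n)\cap(D+D).$$

\begin{lemma}\label{lem:classes}
Let $n\in A$.
\begin{enumerate}
\item The sets $[z]_n$ partition $D+D$, and $[z]_n=[z']_n$ if and only if $z+z'\in U_n$.
\item If $m\in A$ and $m\leq n$, then each $[z]_n$ is contained in $U_m$ or disjoint from it.
\item For $x,y\in D$, the set $[x+y]_n$ depends only on $[x]_n$ and $[y]_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $D+D$, the relation $z+z'\in U_n$ is reflexive and symmetric. It is transitive by \eqref{eq:ultra}, because $z+z''=(z+z')+(z'+z'')$. This gives (1). The partition for $n$ refines the partition for $m$, and $[0]_m=U_m\cap(D+D)$, which gives (2). For (3), apply \eqref{eq:ultra} to $(x+y)+(x'+y')=(x+x')+(y+y')$.
\end{proof}

Let $(l_k)_k$ be any strictly increasing sequence, and let $n_k$ be the least element of $A$ that is at least $l_k$. Thus $A\cap[l_k,l_{k+1})=A\cap[n_k,n_{k+1})$. For a neighborhood $V\s D$ of $0$, put
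$$X_k(V)=\{[x]_{n_{k+1}}:x\in V\cap U_{n_k}\}.$$
For two distinct members of $X_k(D)$, represented by $x,y\in D\cap U_{n_k}$, let
$$e_k([x]_{n_{k+1}},[y]_{n_{k+1}})=[x+y]_{n_{k+1}}.$$
This is well defined by Lemma~\ref{lem:classes}(3). Let $L_k$ be the range of $e_k$.

\begin{lemma}\label{lem:graphs}\hfill
\begin{enumerate}
\item Each $(X_k(D),e_k)$ is a Latin graph, and the sets $L_k$ are pairwise disjoint.
\item For every $c\colon\bigcup_kL_k\to2$ there is a neighborhood $V\s D$ of $0$ such that every $X_k(V)$ is $c$-homogeneous.
\item $|X_k(V)|\geq|B(V)\cap[l_k,l_{k+1})|$ for every neighborhood $V\s D$ of $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $[x+y]_{n_{k+1}}=[x+z]_{n_{k+1}}$, then $y+z\in U_{n_{k+1}}$, and so $[y]_{n_{k+1}}=[z]_{n_{k+1}}$. Hence the graph is Latin. If $x,y\in D\cap U_{n_k}$ represent distinct vertices, then $x+y\in U_{n_k}\setminus U_{n_{k+1}}$ by \eqref{eq:ultra}. By Lemma~\ref{lem:classes}(2), every member of $L_k$ is a subset of $U_{n_k}\setminus U_{n_{k+1}}$. So the $L_k$ are pairwise disjoint.

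(2) By the proof of (1), $\bigcup_kL_k$ is a family of pairwise disjoint open sets. Let $O_i$ be the union of those with color $i$. Then $O_0$ and $O_1$ are disjoint and open, so $0\notin\overline{O_i}$ for some $i$. Choose $V\s D$ such that $V+V$ misses $O_i$. All pairs from every $X_k(V)$ get color $1-i$.

(3) Let $x,y\in V$ have levels $i<m$ in $[l_k,l_{k+1})$. Then $i,m\in A\cap[n_k,n_{k+1})$, so both points represent members of $X_k(V)$. Since $y\in U_m$ and $x\notin U_m$, these members are distinct by Lemma~\ref{lem:classes}(2).
\end{proof}

In the linear case, a single coloring makes the graphs countable, however large $G$ is. The coloring is familiar from the proof that maximal topological groups have countable open subgroups, a result of Malykhin \cite{Mal75}.

\begin{lemma}\label{lem:linear}
If all the $U_n$ are subgroups, then there is a neighborhood $V\s D$ of $0$ such that every $X_k(V)$ is countable.
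\end{lemma}

\begin{proof}
Fix a basis of each vector space $U_{n_k}/U_{n_{k+1}}$. For $z\in U_{n_k}\setminus U_{n_{k+1}}$, let $\|z\|\geq1$ be the size of the support of its coset. Color $z$ by the parity of $\lfloor\log_2\|z\|\rfloor$. Doing this for all $k$ gives two disjoint open color classes. Choose $V\s D$ such that $V+V+V+V$ misses one of them.

Suppose that $X_k(V)$ is uncountable. Then $V\cap U_{n_k}$ meets uncountably many cosets of $U_{n_{k+1}}$. By the $\Delta$-system lemma, there are $x_1,\dots,x_4\in V\cap U_{n_k}$ whose supports form a $\Delta$-system with petals of a common size $d\geq1$. Then $\|x_1+x_2\|=2d$ and $\|x_1+x_2+x_3+x_4\|=4d$. These two points of $V+V+V+V$ have different colors, a contradiction.
\end{proof}

\subsection{No linear or small groups}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Work in $\bM$. Suppose that $H$ is a nondiscrete extremally disconnected group which is linear, or is $\lambda$-narrow for some $\lambda<\beth_\omega$. By Fact~\ref{fact:boolean}, $H$ has an open Boolean subgroup $G$. By Fact~\ref{fact:isbell}, there are sets $U_n$ as in Setup~\ref{setup:group}. If $H$ is linear, we choose them to be open subgroups.

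Let $\mathcal U$ be the resulting ultrafilter, and let $(l_k)_k$ be given by Proposition~\ref{prop:nonrapid}. Form the graphs of \S\ref{sec:graphs} for this sequence. From now on, ``neighborhood'' means a neighborhood of $0$ contained in $D$. By Lemma~\ref{lem:graphs}(3), every neighborhood $V$ satisfies
\begin{equation}\label{eq:large}
|X_k(V)|>2^k\quad\text{for infinitely many }k.
\end{equation}

\begin{claim}\label{claim:bounded}
There are $n\in\omega$ and a neighborhood $V$ such that $|X_k(V)|\leq\theta^{+n}$ for all $k$.
\end{claim}

\begin{proof}[Proof of claim]
In the linear case, use Lemma~\ref{lem:linear}. Otherwise, fix $k$ and cover $H$ by $\lambda$ left translates of $U_{n_{k+1}+1}$. If $x,y\in D$ lie in the same translate, then $x+y\in U_{n_{k+1}}$. Thus $|X_k(D)|\leq\lambda$ for all $k$. Finally, $\lambda<\beth_\omega=\sup_n\theta^{+n}$.
\end{proof}

\begin{claim}
There is a neighborhood $V_0$ such that $|X_k(V_0)|\leq\theta$ for all $k$.
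\end{claim}

\begin{proof}[Proof of claim]
Take $n$ and $V$ as in Claim~\ref{claim:bounded} with $n$ least, and suppose that $n>0$. For each $k$ with $|X_k(V)|=\theta^{+n}$, apply Lemma~\ref{lem:stepdown} to the Latin graph induced on $X_k(V)$. Since the sets $L_k$ are disjoint, the resulting colorings extend to a single $c\colon\bigcup_kL_k\to2$. Take $V'$ from Lemma~\ref{lem:graphs}(2). Each $X_k(V\cap V')$ is a homogeneous subset of $X_k(V)$, so it has size at most $\theta^{+(n-1)}$. This contradicts the minimality of $n$.
\end{proof}

Consider the Latin graphs induced on the sets $X_k(V_0)$. For each coloring $c$ of their labels, Lemma~\ref{lem:graphs}(2), applied to any extension of $c$, gives a neighborhood $V_c\s V_0$ such that all the sets $Y_k(c)=X_k(V_c)$ are $c$-homogeneous. Take $c,c'$ from Proposition~\ref{prop:two}. For all but finitely many $k$,
$$|X_k(V_c\cap V_{c'})|\leq|Y_k(c)\cap Y_k(c')|\leq2^k.$$
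This contradicts \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\bW$ be Laver's model over the constructible universe. By Theorem~\ref{thm:laver}, Fact~\ref{fact:laver}(1) and the L\'evy--Solovay theorem, $\bW$ satisfies the hypotheses of Theorem~\ref{thm:groups} for every uncountable $\theta$. A group of cardinality $\lambda$ is $\lambda$-narrow, so $\bM$ is the required model. In the other direction, CH provides a countable nondiscrete extremally disconnected group with a linear topology \cite{Sirota,Louveau}.
\end{proof}

\begin{cor}
In $\bM$, every extremally disconnected group whose cellularity or Lindel\"of number is less than $\beth_\omega$ is discrete.
\end{cor}

\begin{proof}
A group with Lindel\"of number $\lambda$ is clearly $\lambda$-narrow. So is a group with cellularity $\lambda$: if $V$ is a symmetric open neighborhood of the identity and $(g_iV)_i$ is a maximal disjoint family of its translates, then the sets $g_iVV$ cover the group.
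\end{proof}

\begin{cor}\label{cor:zc}
If $\mathrm{ZFC}$ is consistent, then the existence of a nondiscrete extremally disconnected group is independent of Zermelo set theory with Choice.
\end{cor}

\begin{proof}
In a model of ZFC, the sets of rank less than $\omega+\omega$ form a model of that theory. All of them have cardinality less than $\beth_\omega$. They are closed under power sets, so extremal disconnectedness is computed correctly. Apply this to $\bM$ and to a model of CH.
\end{proof}

\section{Open questions}\label{sec:questions}

Linearity and narrowness were needed only for Claim~\ref{claim:bounded}. Lemma~\ref{lem:stepdown} lowers the size of each graph by one cardinal, and by the Erd\H{o}s--Rado theorem a coloring of pairs cannot do better where GCH holds. Since only finitely many neighborhoods can be intersected, the argument stops at $\beth_\omega$.

\begin{question}
Is every extremally disconnected group in $\bM$ discrete?
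\end{question}

A positive answer would complete the solution of Arhangel'skii's problem. It would follow from a positive answer to the next question.

\begin{question}
Does Lemma~\ref{lem:linear} hold when the sets $U_n$ are not assumed to be subgroups?
\end{question}

Finally, we do not know whether the random reals are necessary.

\begin{question}
Is there a nondiscrete extremally disconnected group in Laver's model over the constructible universe?
\end{question}

\end{document}
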